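\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Qb{\overline{\mathbb Q}}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\den}{den}

\title{The Hadamard quotient theorem for algebraic series and $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pisot conjectured that the termwise quotient of two rational power series is rational whenever its coefficients lie in a finitely generated ring. This was proved by Pourchet and van der Poorten. In 2013, Dimitrov conjectured that, under the same hypothesis, the quotient of an algebraic series by a rational series is algebraic. We prove this conjecture over every number field. More generally, we show that the quotient of a holonomic sequence by a linear recurrence sequence is holonomic unless the height of its first $N$ terms grows faster than every exponential in $N$. In particular, the quotient of a $G$-function by a rational series is a $G$-function as soon as its common denominators grow at most exponentially. The proof combines congruences modulo high powers of primes with a zero estimate for holonomic sequences.
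\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

A classical conjecture of Pisot concerns the termwise division of power series. Suppose that
$$
f(x)=\sum_{n\geq0}a(n)x^n\qquad\text{and}\qquad g(x)=\sum_{n\geq0}b(n)x^n
$$
have coefficients in a field of characteristic zero, and that no $b(n)$ vanishes. Their \emph{Hadamard quotient} is
\begin{equation}\label{eq:quotient}
h(x):=\sum_{n\geq0}c(n)x^n,\qquad c(n):=\frac{a(n)}{b(n)}.
\end{equation}
Pisot predicted that if $f$ and $g$ are rational and the $c(n)$ lie in a finitely generated ring, then $h$ is rational. Pourchet \cite{Pourchet} outlined a proof, and van der Poorten \cite{vdP} completed it (see \cite{Rumely} for a detailed account). Corvaja and Zannier \cite{CZ} later used the Subspace Theorem to treat quotients which are integral only for infinitely many $n$.

Much less has been known when $f$ is not rational. Bellagh and B\'ezivin \cite{BB} studied quotients of holonomic sequences under additional hypotheses. Dimitrov \cite{Dimitrov} conjectured that, over a global field, $h$ is algebraic whenever $f$ is algebraic, $g$ is rational, and the $c(n)$ lie in a finitely generated ring. He proved this in two cases. In the first, $g$ has a simple pole which strictly dominates its other poles at some place. In the second, the poles of $g$ are simple, all the $b(n)$ are units at a suitable set of places of positive density, and the local radii of convergence of $h$ satisfy an explicit inequality. Our first result is the conjecture for number fields, with no condition on $g$.

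\begin{theorem}\label{thm:algebraic}
Let $f\in\Qb[[x]]$ be algebraic over $\Qb(x)$, and let $g\in\Qb[[x]]$ be rational with no vanishing coefficient. If the coefficients of the Hadamard quotient $h$ lie in a finitely generated ring, then $h$ is algebraic over $\Qb(x)$.
\end{theorem}

From now on, all sequences take values in $\Qb$, the series $g$ is rational, and $b(n)\neq0$ for all $n$. None of our statements is affected by discarding finitely many initial terms, so we assume that
\begin{equation}\label{eq:b}
b(n)=\sum_{l=1}^{t}B_l(n)\beta_l^{\,n}\qquad(n\geq0),
\end{equation}
where the $B_l$ are nonzero polynomials and the \emph{roots} $\beta_l$ are distinct and nonzero. We write $\Gamma$ for the multiplicative group generated by the roots.

\begin{example}\label{ex:nodominant}
Let $\alpha=\frac{2+i}{2-i}$ and $\beta=\frac{3+2i}{3-2i}$, and consider
$$
b(n)=4+\alpha^n+\beta^n+(\alpha\beta)^n.
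$$
Since $|\alpha|=|\beta|=1$, this sequence never vanishes. At each place, one of $\alpha$ and $\beta$ has absolute value $1$, so the four roots fall into two pairs of equal absolute value. Hence no root dominates at any place. Theorem~\ref{thm:algebraic} applies to this divisor and to every algebraic $f$.
\end{example}

We deduce Theorem~\ref{thm:algebraic} from a result about arbitrary holonomic sequences. A sequence is \emph{holonomic} if it satisfies a nontrivial linear recurrence with polynomial coefficients. Its values then lie in a number field. For a place $v$ of a number field $K$, let $\|\cdot\|_v$ be the absolute value of the local norm, so that $\prod_v\|z\|_v=1$ for $z\in K^\times$. If $c$ takes values in $K$ and $\Omega\subset\N=\{0,1,2,\dots\}$, we put
$$
H_N(c,\Omega):=\frac1{[K:\Q]}\sum_v\log\max\bigl(\{1\}\cup\{\|c(n)\|_v : n\in\Omega,\ n\leq N\}\bigr).
$$
This logarithmic height does not depend on $K$.

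\begin{theorem}\label{thm:main}
Let $a$ be a holonomic sequence, let $b$ be as in \eqref{eq:b}, and let $c=a/b$.
\begin{enumerate}
\item If $c$ is not holonomic, then for every $\Omega\subset\N$ of natural density one we have
$$
\lim_{N\to\infty}\frac{H_N(c,\Omega)}{N}=\infty.
$$
\item If $c$ is holonomic, then there are a nonzero polynomial $P$ and finitely many exponential polynomials $u_0,u_1,\dots$, with roots in $\Gamma$, such that for all large $n$ we have
$$
P(n)c(n)=\sum_i u_i(n)a(n+i).
$$
\end{enumerate}
\end{theorem}

Let $\den_N(a)$ be the least positive integer whose products with $a(0),\dots,a(N)$ are algebraic integers. The series $f$ is a \emph{$G$-function} if $a$ is holonomic and, for some $C$, both $\den_n(a)$ and the absolute values of all conjugates of $a(n)$ are at most $C^{n+1}$. Algebraic series and diagonals of rational functions are examples.

\begin{cor}\label{cor:G}
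Suppose that $f$ is a $G$-function.
\begin{enumerate}
\item The quotient $h$ is a $G$-function if and only if $\log\den_N(c)=O(N)$.
\item If the $c(n)$ lie in one finitely generated ring for all $n$ in a set of density one, then $c$ is holonomic. If they do so for all $n$, then $h$ is a $G$-function.
\end{enumerate}
\end{cor}

For irreducible recurrences, we can decide which case of Theorem~\ref{thm:main} occurs.

\begin{cor}\label{cor:irreducible}
Suppose that $a$ is not eventually zero and is annihilated by a recurrence operator which is irreducible over $\Qb(n)$. If $\Gamma$ is torsion-free and $t\geq2$, then $c$ is not holonomic. Consequently, $H_N(c,\Omega)/N\to\infty$ for every $\Omega$ of density one.
\end{cor}

\begin{example}\label{ex:apery}
The Ap\'ery numbers $a(n)=\sum_k\binom nk^2\binom{n+k}k^2$ satisfy a recurrence of order two which has no hypergeometric solution (see \cite[Chapter 8]{PWZ}), and which is therefore irreducible. Let $b$ be as in Example~\ref{ex:nodominant}. Corollary~\ref{cor:irreducible} and the inequality \eqref{eq:heightden} below give $\den_N(a/b)^{1/N}\to\infty$.
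\end{example}

We now describe the proof of Theorem~\ref{thm:main}(1) and its relation to earlier work. Pourchet and van der Poorten interpolate $a/b$ by $p$-adic meromorphic functions on the residue classes modulo $p-1$. They deduce that a Hankel determinant of size $L$ has $p$-adic valuation $\gg L^2/p$, and they conclude from the divergence of $\sum(\log p)/p$. We keep this general plan. However, a holonomic sequence usually has no $p$-adic interpolation, and its Hankel determinants need not vanish. We use instead determinants with entries
\begin{equation}\label{eq:entries}
\binom nj c(n+i)\qquad(0\leq i<I,\quad 0\leq j<J),
\end{equation}
where $I$ is large but fixed and $J\to\infty$. Only $1/b$ is interpolated. After its finitely many poles have been cleared, the recurrence for $a$ shows that the sequences \eqref{eq:entries} are congruent modulo $p^m$ to elements of a space of dimension $O(p(J+m))$. The leading constant here is independent of $I$. This gives valuation $\gg L^2/p$ with $L=IJ$.

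It remains to find a nonzero determinant whose rows have indices $n\leq3L$. The usual zero estimates lose a factor which grows with $I$, and this loss would cancel the $p$-adic gain. We therefore prove a zero estimate for difference equations whose main term is $2IJ$. It is modelled on the theorem of Chudnovsky--Chudnovsky \cite{CC83} and Osgood \cite{Osgood} on rational approximations to solutions of differential equations. The device of comparing the spaces of products of degrees $k$ and $k+1$ comes from that circle of ideas (see also Steinmetz \cite{Steinmetz}). Calegari, Dimitrov, and Tang \cite{CDT} use the Chudnovsky--Osgood theorem for a similar purpose in their holonomy bounds.

Section~\ref{sec:background} contains the facts we need about holonomic sequences and $G$-functions. The zero estimate is proved in Section~\ref{sec:zero}, and the $p$-adic estimate in Section~\ref{sec:padic}. In Section~\ref{sec:division} we determine the shape of a holonomic quotient and treat division by polynomials. Section~\ref{sec:proofs} assembles the proofs, and Section~\ref{sec:discussion} discusses the hypotheses.

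\section{Holonomic sequences and \texorpdfstring{$G$}{G}-functions}\label{sec:background}

The zero estimate takes place in a ring generated by all the solutions of a difference system. Here we set up these rings, and we state the two theorems on differential equations which are needed for Theorem~\ref{thm:algebraic}.

\subsection{Algebraic theory}

Let $\cS$ be the ring of germs of sequences, in which two sequences are identified if they agree for all large $n$. It contains the field $F:=\Qb(n)$, and the shift $(\sigma u)(n):=u(n+1)$ is an automorphism of $\cS$ and of $F$. For $u\in\cS$, let $M_u$ be the $F$-span of $u,\sigma u,\sigma^2u,\dots$. Then $u$ is holonomic if and only if $M_u$ has finite dimension, and in that case $\sigma M_u=M_u$. For any $d\geq1$, a sequence $u$ is holonomic if and only if the $d$ sequences $u(dn+r)$, $0\leq r<d$, are holonomic (see \cite{Stanley} for the closure properties of holonomic sequences).

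A \emph{fundamental matrix} is a matrix $Y\in\GL_D(\cS)$ such that $\sigma Y=AY$ for some $A\in\GL_D(F)$. The $F$-algebra $F[Y]$ generated by its entries is mapped onto itself by $\sigma$. Block sums and Kronecker products of fundamental matrices are fundamental, and so is $Y(dn+r)$.

Every nonzero holonomic germ $u$ is an entry of a fundamental matrix. To see this, put $D=\dim_FM_u$. The column $y=(u,\dots,\sigma^{D-1}u)^{T}$ satisfies $\sigma y=Ay$ with $A\in\GL_D(F)$. For a large $n_1$, complete the nonzero vector $y(n_1)$ to an invertible matrix $Y(n_1)$, and define $Y(n+1)=A(n)Y(n)$ for $n\geq n_1$.

The next lemma belongs to the structure theory of van der Put and Singer \cite[Chapters 1 and 4]{vdPS}. We include a direct proof.

\begin{lemma}\label{lem:domain}
If $Y$ is a fundamental matrix, then there is a $d\geq1$ such that $F[Y(dn+r)]$ is a domain for every $0\leq r<d$.
\end{lemma}

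\begin{proof}
The ring $F[Y]$ is reduced and Noetherian, and $\sigma$ permutes its finitely many minimal primes. Choose $d$ so that $\sigma^d$ fixes each of them. Let $\mathfrak k_r$ be the kernel of the surjection $F[Y]\to F[Y(dn+r)]$ given by $u(n)\mapsto u(dn+r)$.

For each minimal prime $\mathfrak p$, choose a column $y_{\mathfrak p}$ of sequences whose germs generate $\mathfrak p$. Then $\sigma^dy_{\mathfrak p}=By_{\mathfrak p}$ for a matrix $B$ over $F[Y]$. Hence, for large $n$, the equality $y_{\mathfrak p}(n)=0$ implies $y_{\mathfrak p}(n+d)=0$. The product of the minimal primes is zero, so for every large $n$ at least one of the vectors $y_{\mathfrak p}(n)$ is zero. Taking $n\equiv r\pmod d$, we find that each $\mathfrak k_r$ contains a minimal prime.

On the other hand, $\bigcap_r\mathfrak k_r=0$. Thus a given minimal prime contains some $\mathfrak k_r$, and by minimality it equals this $\mathfrak k_r$. Since $\sigma$ permutes the $\mathfrak k_r$ transitively, they are all prime.
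\end{proof}

We will need to evaluate identities between germs at indices which are small compared with the degrees of the identities.

\begin{lemma}\label{lem:threshold}
Given sequences $u_1,\dots,u_m$, there is an $n_0$ with the following property. If $\Phi$ is a polynomial over $\Qb$ and $\Phi(n,u_1(n),\dots,u_m(n))=0$ for all large $n$, then this holds for all $n\geq n_0$.
\end{lemma}

\begin{proof}
Such polynomials form an ideal. Choose $n_0$ which works for a finite set of generators.
\end{proof}

For $\Qb$-subspaces $V,V'\subset\cS$, we write $VV'$ for the span of the products $vv'$, and we define $V^k$ accordingly.

\begin{definition}
A $\Qb$-subspace of $\cS$ is \emph{full} if it is spanned by the entries of $\lambda Z$, where $Z$ is a fundamental matrix and $\lambda$ is a row vector over $F$.
\end{definition}

\begin{lemma}\label{lem:full}
Sums and products of full spaces are full. If $Y$ is a fundamental matrix, then every finite subset of $F[Y]$ lies in a full space contained in $F[Y]$.
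\end{lemma}

\begin{proof}
Suppose that $V$ and $V'$ arise from $\lambda Z$ and $\lambda'Z'$. Then $V+V'$ arises from $(\lambda,\lambda')(Z\oplus Z')$, and $VV'$ arises from $(\lambda\otimes\lambda')(Z\otimes Z')$. The span of an element of $F$ is full (take $Z=1$), and so is the span of a row of $Y$. The second claim follows by taking sums and products of these spaces.
\end{proof}

\subsection{Arithmetic theory}

The following two results are used only in Lemma~\ref{lem:polynomial}. The first combines a theorem of Chudnovsky--Chudnovsky \cite{CC85} with a theorem of Katz \cite{Katz}. Complete accounts are in \cite{Andre} and \cite{DGS}.

\begin{theorem}\label{thm:exponents}
A nonzero differential operator over $\Qb(x)$ of least order annihilating a given $G$-function has only regular singularities, and all its exponents are rational.
\end{theorem}

The second is Andr\'e's extension to algebraic functions of a theorem of P\'olya. It also follows from the solvable case of Grothendieck's $p$-curvature conjecture, for which see \cite{Bost}.

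\begin{theorem}[{\cite[Chapter VIII]{Andre}}]\label{thm:primitive}
If $y\in\Qb[[x]]$ has coefficients in a finitely generated ring and $dy/dx$ is algebraic over $\Qb(x)$, then $y$ is algebraic over $\Qb(x)$.
\end{theorem}

Finally, we record Liouville's inequality for $b$. By \eqref{eq:b}, the logarithmic Weil height of the nonzero number $b(n)$ is $O(n+1)$. Hence, at any fixed place $v$ of a number field containing the data in \eqref{eq:b}, we have
\begin{equation}\label{eq:liouville}
\bigl|\log\|b(n)\|_v\bigr|=O(n+1).
\end{equation}

\section{A zero estimate}\label{sec:zero}

In this section we bound the number of long runs of zeros in a linear combination of holonomic sequences with polynomial coefficients. What matters for us is that the factor $2$ below is absolute.

\begin{prop}\label{prop:zero}
Let $Y$ be a fundamental matrix such that $F[Y]$ is a domain, and let $w_0,\dots,w_{I-1}$ be sequences with germs in $F[Y]$. There are integers $n_0,\ell,C$ with the following property. If $J\geq1$, if $p_0,\dots,p_{I-1}\in\Qb[n]$ have degree less than $J$, and if the germ of
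$$
R(n):=\sum_{i=0}^{I-1}p_i(n)w_i(n)
$$
is nonzero, then
$$
\#\{n\geq n_0 : R(n)=R(n+1)=\dots=R(n+\ell-1)=0\}\leq2IJ+C.
$$
\end{prop}

\begin{proof}
We begin with choices which do not depend on $J$ or on the $p_i$. By Lemma~\ref{lem:full}, there is a full space $V\subset F[Y]$ containing $1$ and all the $w_i$. Since $1\leq\dim V^k\leq(k+1)^{\dim V}$, we can fix $k\geq1$ with
\begin{equation}\label{eq:doubling}
\dim V^{k+1}\leq2\dim V^k.
\end{equation}
Put $\ell:=I\dim V^{k+1}$. The space $V^{k+1}$ is full, so it is spanned by the entries of a row $y=\lambda Z$, where $\sigma Z=AZ$. Choose sequences representing $y$, $Z$, and a basis of $V$. Take $n_0$ so large that, at all integers $n\geq n_0$, the matrices $\lambda$ and $A$ have no pole, $Z(n)$ is invertible, and
$$
y(n)=\lambda(n)Z(n),\qquad Z(n+1)=A(n)Z(n).
$$
We also require that $n_0$ satisfy Lemma~\ref{lem:threshold} for the $w_i$, the basis of $V$, and the entries of $y$, taken together. Each element of the algebra $\Qb[n,V]\subset\cS$ then has a well-defined value at every $n\geq n_0$, and evaluation is a ring homomorphism.

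For $0\leq j\leq\ell$, let
$$
\mu_j(n):=\lambda(n+j)A(n+j-1)\cdots A(n),
$$
so that $y(n+j)=\mu_j(n)Z(n)$ for $n\geq n_0$. Let $\delta$ be the least common denominator of these rows. It has no integer zero $n\geq n_0$. Let $C_1$ bound the degrees of the entries of the $\delta\mu_j$.

Now let the $p_i$ be given, and consider the $\Qb$-vector space
$$
U:=\sum_{i=0}^{I-1}p_iV^{k+1}\subset\Qb[n,V].
$$
We have $\dim U\leq\ell$ and $RV^k\subset U$. Since $F[Y]$ is a domain and $R\neq0$, we also have
\begin{equation}\label{eq:subspace}
\dim RV^k=\dim V^k.
\end{equation}
The space $U$ is spanned by the entries of the row $\mathbf u=(p_0y,\dots,p_{I-1}y)$. If $\mathbf Z$ is the block sum of $I$ copies of $Z$, then for every $j\geq0$ we can write $\sigma^j\mathbf u=\Lambda_j\mathbf Z$ with a row $\Lambda_j$ over $F$. For $j\leq\ell$, it is given by
$$
\Lambda_j(n)=\bigl(p_0(n+j)\mu_j(n),\ \dots,\ p_{I-1}(n+j)\mu_j(n)\bigr).
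$$
Let $s$ be the least index for which $\Lambda_s$ lies in the $F$-span of $\Lambda_0,\dots,\Lambda_{s-1}$. Let $\Lambda$ be the matrix with rows $\Lambda_0,\dots,\Lambda_{s-1}$. It has rank $s$ over $F$.

We claim that $s=\dim U$. All elements of $U$ satisfy the same monic recurrence of order $s$ over $F$, so $\dim U\leq s$. Conversely, for large $n$ the matrix $\Lambda(n)\mathbf Z(n)$ has rank $s$, and its columns span the image of the evaluation map
$$
\mathrm{ev}_n:U\longrightarrow\Qb^{\,s},\qquad u\longmapsto(u(n),\dots,u(n+s-1)).
$$
This proves the claim. In particular, $s\leq\ell$.

By the choice of $n_0$, the columns of $\Lambda(n)\mathbf Z(n)$ span the image of $\mathrm{ev}_n$ for every $n\geq n_0$. Suppose that $n\geq n_0$ and $R(n)=\dots=R(n+\ell-1)=0$. Then $RV^k\subset\ker\mathrm{ev}_n$. As $\mathbf Z(n)$ is invertible, \eqref{eq:subspace} gives
\begin{equation}\label{eq:rankdrop}
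\rank\Lambda(n)\leq s-\dim V^k.
\end{equation}

Choose a nonzero $s\times s$ minor of $\delta\Lambda$. It is a polynomial of degree at most $\ell(J+C_1)$. The determinant of a square polynomial matrix vanishes at a point to order at least the corank of the matrix at that point. By \eqref{eq:rankdrop}, our minor therefore vanishes to order at least $\dim V^k$ at each $n$ that we are counting. By \eqref{eq:doubling}, the number of such $n$ is at most
\[
\frac{\ell(J+C_1)}{\dim V^k}\leq2IJ+2IC_1.\qedhere
\]
\end{proof}

\section{A \texorpdfstring{$p$}{p}-adic determinant computation}\label{sec:padic}

We next show that determinants with entries \eqref{eq:entries} are highly divisible at many primes. Throughout this section, we fix a recurrence
\begin{equation}\label{eq:recurrence}
\sum_{i=0}^{\rho}e_i(n)a(n+i)=0\qquad(n\geq0),
\end{equation}
where $\rho\geq1$, the $e_i$ are polynomials of degree at most $e$, and $e_\rho\neq0$. Let $K$ be a number field containing the values of $a$, the roots $\beta_l$, and the coefficients of the $e_i$ and the $B_l$.

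\begin{definition}
An odd prime $p$ is \emph{good} if it splits completely in $K$ and, at the places above $p$, the $\beta_l$ are units and the $B_l$ have integral coefficients.
\end{definition}

For each good prime we fix an embedding $K\subset\Q_p$. The corresponding absolute value $\|\cdot\|_v$ is the usual $|\cdot|_p$, and $b(n)\in\Z_p$ for all $n$. The good primes have positive density, so
\begin{equation}\label{eq:divergence}
\sum_{p\ \mathrm{good}}\frac{\log p}{p}=\infty.
\end{equation}

The first two lemmas concern only $b$. They are of the kind used in \cite{vdP,Rumely}.

\begin{lemma}\label{lem:interpolation}
Let $p$ be good. For each residue class $r$ modulo $p-1$, there are a nonzero polynomial $Q_r\in\Q_p[z]$ and a series
$$
E_r(z)=1+\sum_{k\geq1}\epsilon_{r,k}z^k\in\Z_p[[z]],\qquad\ord_p\epsilon_{r,k}>k/3,
$$
such that $b(n)E_r(n)=Q_r(n)$ for all $n\geq0$ in this class. In particular, $\ord_pQ_r(n)=\ord_pb(n)\geq0$ for these $n$.
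\end{lemma}

\begin{proof}
Write $\beta_l=\zeta_l\exp(\tau_l)$ with $\zeta_l^{p-1}=1$ and $\tau_l\in p\Z_p$. On the class $r$, the sequence $b$ agrees with the nonzero series
$$
b_r(z):=\sum_lB_l(z)\zeta_l^{\,r}\exp(\tau_lz).
$$
Since $\ord_p(\tau_l^k/k!)\geq k/2$, this series converges on the closed disc $|z|_p\leq p^{1/3}$. The Weierstrass preparation theorem on this disc gives $b_r=Q_rG_r$ over $\Q_p$, where $Q_r$ is a polynomial, $G_r(0)=1$, and $G_r-1$ has Gauss norm less than $1$ on the disc. The series $E_r:=1/G_r$ has the same two properties, which gives the bound on its coefficients. Its values on $\Z_p$ are units.
\end{proof}

\begin{lemma}\label{lem:average}
If $p$ is good, then $\sum_{n=0}^N\ord_pb(n)=O(N)$.
\end{lemma}

\begin{proof}
It suffices to sum over one class $r$ modulo $p-1$. For each zero $z$ of $Q_r$ in $\overline{\Q}_p$, choose $n_z\leq N$ in this class for which $\ord_p(n_z-z)$ is largest. There are boundedly many indices $n_z$, and each contributes $O(N)$ by \eqref{eq:liouville}. For any other $n\leq N$ in the class, the ultrametric inequality gives $\ord_p(n-z)\leq\ord_p(n-n_z)$. Counting zeros with multiplicity, we obtain
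$$
\ord_pb(n)=\ord_pQ_r(n)\leq O(1)+\sum_z\ord_p(n-n_z).
$$
For each $z$, the sum of $\ord_p(n-n_z)$ over these $n$ is at most $2\ord_p(N!)\leq N$.
\end{proof}

The sequence $a$ enters the estimate only through the following dimension count.

\begin{lemma}\label{lem:dimension}
If $I\geq\rho$ and $D\geq1$, then the sequences $n^ja(n+i)$ with $0\leq i<I$ and $0\leq j<D$ span a space of dimension at most $\rho D+Ie$ over any field containing $K$.
\end{lemma}

\begin{proof}
This is clear if $D\leq e$. Otherwise, replace $n$ by $n+i$ in \eqref{eq:recurrence} and multiply by $n^j$, where $0\leq i<I-\rho$ and $0\leq j<D-e$. The resulting relations among our $ID$ sequences are independent because $e_\rho\neq0$. The dimension is therefore at most $ID-(I-\rho)(D-e)\leq\rho D+Ie$.
\end{proof}

\begin{prop}\label{prop:padic}
Fix a good prime $p$ and an integer $I\geq4\rho p$. For $J\geq1$, put $L=IJ$ and let $n_1,\dots,n_L$ be distinct integers in $[0,3L-I]$. Define
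\begin{equation}\label{eq:Delta}
\Delta:=\det\left(\binom{n_\nu}{j}c(n_\nu+i)\right)_{\nu,\,(i,j)},
\end{equation}
where $1\leq\nu\leq L$, $0\leq i<I$, and $0\leq j<J$. Let $C_p$ be the maximum of $1$ and the numbers $|c(n_\nu+i)|_p$. As $J\to\infty$, we have
$$
\log|\Delta|_p\leq L\log C_p-\frac{\log p}{27\rho p}L^2+O(L),
$$
with an implied constant independent of $J$ and of the $n_\nu$.
\end{prop}

\begin{proof}
Write $Q(n)=Q_r(n)$ and $E(n)=E_r(n)$, where $r$ is the class of $n$ modulo $p-1$. By Lemma~\ref{lem:interpolation}, we have $c(n)Q(n)=a(n)E(n)$. Let $\kappa$ be the power of $p$ with $|\kappa|_p=1/C_p$. Multiply the row of \eqref{eq:Delta} with index $n=n_\nu$ by $\kappa\prod_{i=0}^{I-1}Q(n+i)$. We obtain a matrix $X$ with entries
\begin{equation}\label{eq:cleared}
\kappa\,a(n+i)\binom njE(n+i)\prod_{\substack{0\leq i'<I\\ i'\neq i}}Q(n+i').
\end{equation}
The number $\kappa a(n+i)=\kappa c(n+i)b(n+i)$ lies in $\Z_p$, and so do the remaining factors. By Lemma~\ref{lem:average},
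\begin{equation}\label{eq:compare}
\log|\Delta|_p\leq\log|\det X|_p+L\log C_p+O(L).
\end{equation}

Put $m:=\lfloor L/(9\rho p)\rfloor$. Let $X'$ be obtained from \eqref{eq:cleared} by deleting the terms of degree at least $3m$ from every series $E_r$. Then $X'$ has entries in $\Z_p$, and Lemma~\ref{lem:interpolation} gives
$$
X\equiv X'\pmod{p^m}.
$$
On the rows with $n$ in a fixed class modulo $p-1$, the column $(i,j)$ of $X'$ equals $a(n+i)$ times a polynomial in $n$ of degree less than $J+3m+I\max_r\deg Q_r$. We apply Lemma~\ref{lem:dimension} to each class and add the results. For large $J$, this yields
$$
\rank_{\Q_p}X'\leq\rho p(J+3m)+O(1)\leq\frac L4+\frac L3+O(1)\leq\frac{2L}3.
$$
By the Smith normal form, there is an $S\in\GL_L(\Z_p)$ such that at least $L/3$ columns of $X'S$ vanish. The corresponding columns of $XS$ are divisible by $p^m$. Hence
$$
\ord_p\det X\geq\frac{mL}3\geq\frac{L^2}{27\rho p}-\frac L3,
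$$
and the proposition follows from \eqref{eq:compare}.
\end{proof}

\section{Division by exponential polynomials}\label{sec:division}

Once a quotient is known to be holonomic, its shape can be found algebraically. Let $\cE\subset\cS$ be the $F$-span of the sequences $\gamma^n$ with $\gamma\in\Gamma$. This is a $\sigma$-stable ring containing $b$.

\begin{lemma}\label{lem:simple}
If $\mathfrak a$ is a nonzero ideal of $\cE$ with $\sigma\mathfrak a\subset\mathfrak a$, then $\mathfrak a=\cE$.
\end{lemma}

\begin{proof}
Choose a nonzero $u\in\mathfrak a$ which is a sum of as few terms $\varphi(n)\gamma^n$, with $\varphi\in F^\times$ and $\gamma\in\Gamma$, as possible. These terms are units of $\cE$, so we may assume that one of them is $1$. Then $\sigma u-u\in\mathfrak a$ is a sum of fewer terms, and so it is zero. Thus $u$ is a nonzero constant.
\end{proof}

\begin{lemma}\label{lem:shape}
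If $c=a/b$ is holonomic, then $c$ lies in $\cE M_a=\sum_{\gamma\in\Gamma}\gamma^nM_a$.
\end{lemma}

\begin{proof}
Consider the ideal $\mathfrak a:=\{u\in\cE : uM_c\subset\cE M_a\}$. Since $\sigma M_c=M_c$ and $\sigma(\cE M_a)\subset\cE M_a$, we have $\sigma\mathfrak a\subset\mathfrak a$. Choose $D$ so that $c,\dots,\sigma^Dc$ span $M_c$. The identities $\sigma^ib\cdot\sigma^ic=\sigma^ia$ show that $\prod_{i=0}^D\sigma^ib\in\mathfrak a$. This product is nonzero because $b$ never vanishes. Lemma~\ref{lem:simple} now gives $1\in\mathfrak a$.
\end{proof}

Lemma~\ref{lem:shape} leaves a polynomial in $n$ in the denominator. We remove it with the theorems quoted in Section~\ref{sec:background}. Put $\theta=x\frac d{dx}$.

\begin{lemma}\label{lem:polynomial}
Let $y$ be a $G$-function with coefficients in a finitely generated ring. If $P(\theta)y$ is algebraic for some nonzero polynomial $P$ over $\Qb$, then $y$ is algebraic.
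\end{lemma}

\begin{proof}
For $\alpha\in\Qb$, the series $(\theta+\alpha)y$ is again a $G$-function with coefficients in a finitely generated ring. By induction on $\deg P$, we may therefore assume that $w:=(\theta+\alpha)y$ is algebraic.

First suppose that $\alpha=r/d$ with $r\in\Z$ and $d\geq1$. The Laurent series $\tilde y(x):=x^ry(x^d)$ has coefficients in a finitely generated ring, and $\theta\tilde y=d\cdot x^rw(x^d)$ is algebraic. Subtracting the polar part of $\tilde y$ and applying Theorem~\ref{thm:primitive}, we find that $\tilde y$ is algebraic. Hence so is $y$.

Now suppose that $\alpha\notin\Q$. Let $W$ be the $\Qb(x)$-span of $w$ and its derivatives. Its elements are algebraic, so it suffices to show that $y\in W$. If not, there is a $\Qb(x)$-linear map
$$
W\oplus\Qb(x)y\longrightarrow\Qb(x)x^{-\alpha}
$$
which vanishes on $W$ and sends $y$ to $x^{-\alpha}$. It commutes with $\theta$, since $\theta y=-\alpha y+w$. Thus every differential operator annihilating $y$ annihilates $x^{-\alpha}$. The minimal operator of $y$ then has the irrational exponent $-\alpha$ at $0$, contrary to Theorem~\ref{thm:exponents}.
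\end{proof}

\section{Proofs of Theorems \ref{thm:algebraic} and \ref{thm:main} and of the corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (2) follows from Lemma~\ref{lem:shape} by clearing denominators.

For part (1), assume that $c$ is not holonomic. The germ of $a$ is then nonzero. Let $Y$ be the block sum of a fundamental matrix having $a$ as an entry and the $1\times1$ matrices $(\beta_l^{\,n})$, so that $a,b\in F[Y]$. Let $d$ be given by Lemma~\ref{lem:domain}. For some $r$, the sequence $c'(n):=c(dn+r)$ is not holonomic. The set $\Omega':=\{n : dn+r\in\Omega\}$ has density one, and
$$
H_{dN+r}(c,\Omega)\geq H_N(c',\Omega').
$$
Since $H_N$ is nondecreasing in $N$, it suffices to treat $c'$. We may therefore assume that $a,b\in F[Y]$ and that $F[Y]$ is a domain.

Choose $\rho$ and $K$ as in Section~\ref{sec:padic}. Let $T$ be any nonempty finite set of good primes, and fix $I\geq4\rho\max T$. For $0\leq i<I$, the sequence
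$$
w_i(n):=a(n+i)\prod_{\substack{0\leq i'<I\\ i'\neq i}}b(n+i')
$$
has its germ in $F[Y]$. Let $J$ be large, put $L=IJ$, and let $\Omega_L$ be the set of $n\in[0,3L-I]$ such that $n,\dots,n+I-1$ all lie in $\Omega$. This set omits only $o(L)$ integers of $[0,3L]$.

We claim that the $L$ sequences \eqref{eq:entries} are linearly independent on $\Omega_L$. Otherwise there are polynomials $p_i$ of degree less than $J$, not all zero, such that
$$
R(n):=\sum_{i=0}^{I-1}p_i(n)w_i(n)=\left(\prod_{i=0}^{I-1}b(n+i)\right)\sum_{i=0}^{I-1}p_i(n)c(n+i)
$$
vanishes on $\Omega_L$. The germ of $R$ is nonzero because $c$ is not holonomic. The constants $n_0,\ell,C$ of Proposition~\ref{prop:zero} do not depend on $J$. Hence there are at least $3L-o(L)$ integers $n\geq n_0$ with $R(n)=\dots=R(n+\ell-1)=0$, while the proposition allows at most $2L+C$. This proves the claim for large $J$.

We can thus choose $n_1,\dots,n_L\in\Omega_L$ for which the determinant $\Delta\in K$ in \eqref{eq:Delta} is nonzero. For each place $v$ of $K$, let $C_v'$ be the maximum of $1$ and the numbers $\|c(n)\|_v$ with $n\in\Omega$ and $n\leq3L$. At every finite place, we have
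$$
\log\|\Delta\|_v\leq L\log C_v'.
$$
At an infinite place, the bound $\binom{n_\nu}j\leq2^{3L}$ gives, for large $L$,
$$
\log\|\Delta\|_v\leq L\log C_v'+[K_v:\mathbb R]\bigl(\log L!+3L^2\log2\bigr)\leq L\log C_v'+3[K_v:\mathbb R]L^2.
$$
At the chosen place above each $p\in T$, we use Proposition~\ref{prop:padic} instead, noting that $C_p\leq C_v'$. The product formula now yields
$$
0\leq[K:\Q]\bigl(L\,H_{3L}(c,\Omega)+3L^2\bigr)-\frac{L^2}{27\rho}\sum_{p\in T}\frac{\log p}p+O(L).
$$
For a large $N$, take $J=\lfloor N/(3I)\rfloor$. By monotonicity of $H_N$, we obtain
$$
\liminf_{N\to\infty}\frac{H_N(c,\Omega)}N\geq\frac1{81\rho[K:\Q]}\sum_{p\in T}\frac{\log p}p-1.
$$
Neither $\rho$ nor $K$ depends on $T$. By \eqref{eq:divergence}, the right side can be made arbitrarily large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:G}]
Since $f$ is a $G$-function, \eqref{eq:liouville} shows that
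\begin{equation}\label{eq:localgrowth}
\log\max(1,\|c(n)\|_v)=O(n+1)
\end{equation}
at each fixed place $v$. Using this at the infinite places, we get
\begin{equation}\label{eq:heightden}
H_N(c,\N)\leq\log\den_N(c)+O(N).
\end{equation}
If $\log\den_N(c)=O(N)$, then $c$ is holonomic by Theorem~\ref{thm:main}(1), and so $h$ is a $G$-function. The converse is part of the definition. This proves (1).

A finitely generated subring of $\Qb$ lies in a number field and is integral outside a finite set of places. If it contains $c(n)$ for all $n\in\Omega$, then \eqref{eq:localgrowth} gives $H_N(c,\Omega)=O(N)$. So $c$ is holonomic when $\Omega$ has density one. When $\Omega=\N$, the same bound gives $\log\den_N(c)=O(N)$, and (1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
An algebraic series is holonomic, and it is a $G$-function by Eisenstein's theorem. By Corollary~\ref{cor:G}(2), $h$ is a $G$-function. By Theorem~\ref{thm:main}(2), there is a nonzero polynomial $P$ such that $P(\theta)h$ differs by a polynomial from a finite linear combination of series
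$$
\sum_{n\geq0}n^j\gamma^na(n+i)x^n.
$$
Each of these is obtained from $f$ by subtracting a polynomial, dividing by $x^i$, replacing $x$ by $\gamma x$, and applying $\theta^j$. These operations preserve algebraicity. Hence $P(\theta)h$ is algebraic, and Lemma~\ref{lem:polynomial} shows that $h$ is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irreducible}]
By hypothesis, $M_a$ is a simple module over the skew polynomial ring $F[\sigma]$, and so is each $\gamma^nM_a$. Let $D=\dim_FM_a$. If $\gamma^nM_a\cong(\gamma')^nM_a$, then taking determinants gives
$$
(\gamma/\gamma')^D=\varphi(n+1)/\varphi(n)
$$
for some $\varphi\in F^\times$. The right side tends to $1$, so $\gamma=\gamma'$ because $\Gamma$ is torsion-free. A sum of pairwise non-isomorphic simple submodules is direct. Therefore $\cE M_a=\bigoplus_{\gamma\in\Gamma}\gamma^nM_a$.

Suppose that $c$ is holonomic. By Lemma~\ref{lem:shape}, it is a nonzero element of this direct sum. Fix a total order on the free abelian group $\Gamma$ which is compatible with multiplication. Let $\gamma_-\leq\gamma_+$ be the extreme indices at which $c$ has a nonzero component, and let $\beta_-<\beta_+$ be the extreme roots of $b$. Then $bc$ has nonzero components at the two distinct indices $\beta_-\gamma_-$ and $\beta_+\gamma_+$. This is impossible, since $bc=a\in M_a$. The last assertion follows from Theorem~\ref{thm:main}(1).
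\end{proof}

\section{Examples and further remarks}\label{sec:discussion}

We close by explaining the role of the hypotheses and the limits of the method.

\subsection{The two conditions on denominators}

The condition in Corollary~\ref{cor:G}(1) cannot replace the one in Theorem~\ref{thm:algebraic}. Take $f=(1-4x)^{-1/2}$, so that $a(n)=\binom{2n}n$. Dividing by $n+1$ gives the Catalan numbers, which are integers and have an algebraic generating series. Dividing by $2n+1$ gives
$$
\sum_{n\geq0}\binom{2n}n\frac{x^n}{2n+1}=\frac{\arcsin(2\sqrt x)}{2\sqrt x}.
$$
Here $\den_N(c)$ divides the least common multiple of $1,\dots,2N+1$, and the quotient is a transcendental $G$-function. The example $a(n)=1$, $b(n)=n+1$ shows that the polynomial $P$ in Theorem~\ref{thm:main}(2) cannot be omitted.

\subsection{Cases which are not covered}

Dimitrov formulates his conjecture for all global fields, and we have treated number fields only. The proof uses \eqref{eq:b} to interpolate $1/b$, so it does not apply to a general algebraic or holonomic divisor. Finally, Theorem~\ref{thm:main}(1) gives no information about divisibility when $a$ has factorial growth, since $H_N(c,\Omega)/N$ is then unbounded for archimedean reasons. We do not know whether an integral quotient $a/b$ must be holonomic in that case.

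\end{document}
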